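\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{$\diamond$}

\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Hom}{Hom}

\title{The Birman-Craggs-Johnson algebra and the\\
mod 2 cohomology of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brendle and Farb asked for the structure of the algebra generated by the degree one classes in the mod $2$ cohomology of the Torelli group. We determine this algebra in infinite genus, and in genus $g$ we determine every subalgebra generated by at most $(g-3)/7$ such classes. The full algebra is nonzero up to the cohomological dimension. This gives $2$-torsion in $H_k(\I_g,\Z)$ for all $1\le k\le 3g-7$.

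Using the $K$-theory of surface bundles, we also show that in each degree $2^j\geq 2$, for large genus, the algebra needs a new relation and the whole cohomology ring needs new generators. The generators are Stiefel-Whitney classes of twisted Dirac operators.
\end{abstract}

\tableofcontents

\section{Introduction}

Write $\Sigma_{g,1}$ for a compact oriented surface of genus $g$ with connected nonempty boundary, $\Mod_{g,1}$ for its mapping class group, and $H=H_1(\Sigma_{g,1},\Z)$. The \emph{Torelli group} $\I_{g,1}$ consists of the mapping classes that act trivially on $H$, so that
$$1\to\I_{g,1}\to\Mod_{g,1}\to\Sp(2g,\Z)\to1$$
is exact. Twists about separating curves generate a subgroup $\K_{g,1}$. The Torelli group of the closed surface $\Sigma_g$ is denoted $\I_g$.

For $g\ge3$, Johnson \cite{Jo4} showed that two maps together detect the abelianization of $\I_{g,1}$. One is the Johnson homomorphism $\tau:\I_{g,1}\to\wedge^3H$. The other is the \emph{Birman-Craggs-Johnson (BCJ) homomorphism} $\sigma:\I_{g,1}\to B_3$ of \cite{BC,Jo1}, which is built from Rochlin's invariant and takes values in a space of Boolean polynomials. In particular $H^1(\I_{g,1},\F_2)=B_3^*$. The following problem comes from Brendle and Farb \cite{BF}.

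\bigskip\noindent
{\bf Problem. }Describe the algebra that the degree one classes generate in the cohomology of $\I_{g,1}$, with coefficients in $\Q$ and in $\F_2$.

\paragraph{Rational cohomology.}
Over $\Q$ the problem is now solved in a stable range. Hain \cite{Hai} and Sakasai \cite{Sak} studied degrees two and three. Kupers and Randal-Williams \cite{KRW} computed the whole stable cohomology ring under finiteness and algebraicity hypotheses. These were verified by Minahan and Putman \cite{MP} in degree two and by Gaifullin \cite{Ga} in general. In the stable range the rational cohomology ring is generated in degree one.

\paragraph{The Birman-Craggs-Johnson algebra.}
Let $A_g\subset H^*(\I_{g,1},\F_2)$ be the subalgebra generated in degree one. Brendle and Farb used abelian cycles to bound its degree two part from below. Faes, Massuyeau and Sato \cite{FMS} computed the second lower central quotient of the Torelli group, which governs the quadratic relations. Vladimirov \cite{Vl1,Vl2} studied abelian cycles of separating twists; in $H_k(\I_g,\Z)$ these are killed by $2$, and they vanish for $k\geq g$.

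Our results concern all degrees. Call a class in $H^1(\I_{g,1},\F_2)$ \emph{integral} if it is the reduction of an integer class.

\begin{theorem}\label{thm:free}
Let $\theta_1,\dots,\theta_m$ be a basis of a subspace $\Theta\subset H^1(\I_{g,1},\F_2)$, chosen so that $\theta_1,\dots,\theta_r$ span the integral classes in $\Theta$. If $g\ge7m+3$, then the subalgebra generated by $\Theta$ is
$$\F_2[\theta_1,\dots,\theta_m]/(\theta_1^2,\dots,\theta_r^2,\ \theta_{r+1}^4,\dots,\theta_m^4).$$
\end{theorem}

A linear bound on $m$ is necessary, since products of more than $3g-2$ classes vanish. Theorem~\ref{thm:free} solves the mod $2$ problem for the stable Torelli group $\I_\infty=\bigcup_g\I_{g,1}$.

\begin{corollary}\label{cor:infinite}
The subalgebra of $H^*(\I_\infty,\F_2)$ generated in degree one is the symmetric algebra on $H^1(\I_\infty,\F_2)$ modulo the relations $\theta^2=0$ for integral $\theta$ and $\theta^4=0$ for all $\theta$.
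\end{corollary}

Bestvina, Bux and Margalit \cite{BBM} proved that $\I_g$ has cohomological dimension $3g-5$; that of $\I_{g,1}$ is then $3g-2$. Abelian subgroups of $\I_g$ have rank at most $2g-3$ \cite{Va}, so abelian cycles cannot reach the top degrees. Products of BCJ classes do.

\begin{theorem}\label{thm:top}
Let $g\ge3$.
\begin{enumerate}
\item The algebra $A_g$ is nonzero in every degree from $0$ to $3g-2$. The subalgebra of $H^*(\I_g,\F_2)$ generated in degree one is nonzero in every degree from $0$ to $3g-5$.
\item The group $\Z/2$ is a direct summand of $H_k(\I_{g,1},\Z)$ for $1\le k\le3g-4$, and of $H_k(\I_g,\Z)$ for $1\le k\le 3g-7$.
\end{enumerate}
\end{theorem}

Homology in the cohomological dimension is always torsion-free. So $3g-6$ is the only degree in which the theorem does not decide whether $H_*(\I_g,\Z)$ has torsion.

\paragraph{Relations.}
In finite genus there are further relations, each involving many classes. One might hope that the quadratic ones generate the rest. In fact no bound on the degree suffices, and the same is true at every prime.

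A \emph{relation} mod $p$ is a homogeneous element of the free graded-commutative algebra on $H^1(\I_{g,1},\F_p)$ that vanishes in $H^*(\I_{g,1},\F_p)$. (For $p=2$ the free algebra is polynomial.) It is \emph{minimal} if it is not in the ideal generated by the relations of lower degree.

\begin{theorem}\label{thm:relations}
Let $p$ be a prime and $k$ a power of $p$. If $g\ge8k$, there is a minimal relation mod $p$ of degree $2k$.
\end{theorem}

The relations we find are the Chern classes of a single explicit virtual vector bundle over the torus $K(\wedge^3H,1)$.

\paragraph{Generators.}
In contrast with the rational case, the mod $2$ cohomology ring is not stably generated in degree one, or in any bounded range of degrees.

\begin{theorem}\label{thm:generators}
Let $k\ge2$ be a power of $2$, and let $g\ge3k+4$. Every homogeneous generating set of the ring $H^*(\I_{g,1},\F_2)$ has at least
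$$8\binom g3+4\binom g2$$
elements of degree $k$. The same holds for $H^*(\I_g,\F_2)$.
\end{theorem}

The new classes are the Stiefel-Whitney classes $w_k$ of certain real index bundles, whose classes $w_1$ are components of $\sigma$. They detect cycles that $\sigma$ does not.

\begin{corollary}\label{cor:kernel}
For $g\ge7$, there is a sum of abelian cycles of separating twists that is nonzero in $H_2(\I_g,\Z)$ and is killed by the map induced by the BCJ homomorphism.
\end{corollary}

This contradicts the injectivity asserted in \cite[Theorem 2]{Vl2}. It does not affect the finite dimensionality proved there. The reason for the kernel is that $w_2$ evaluates on disjointly supported pairs as a bilinear form which is symmetric but not alternating.

\paragraph{Methods and limits.}
Theorem~\ref{thm:top} uses subgroups introduced by Mess \cite{Me}. Theorems~\ref{thm:relations} and~\ref{thm:generators} use abelian cycles, as in \cite{Sak,BF}, together with $K$-theoretic versions of the fiber integrals and contraction relations of \cite{KM,KRW}. Heap \cite{He} interpreted the Birman-Craggs homomorphisms through spin bordism, and Ebert \cite{Eb} studied characteristic classes of spin surface bundles; our index bundles are in that spirit.

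We do not obtain a complete presentation of $A_g$ in finite genus. That part of the problem remains open, and Theorem~\ref{thm:relations} constrains the form of any answer.

\section{The Birman-Craggs-Johnson homomorphism}

Cohomology has $\F_2$ coefficients unless others are shown. A \emph{subsurface} is always connected with one boundary component, and $\I(S)$ is the Torelli group of a subsurface $S$. We fix a symplectic basis $a_1,b_1,\dots,a_g,b_g$ of $H$ and write $H/2=H\otimes\F_2$.

\subsection{Johnson's theorems}

Let $\Omega$ be the set of functions $q:H/2\to\F_2$ with $q(x+y)=q(x)+q(y)+x\cdot y$. Each $x\in H$ gives a function $\bar x:\Omega\to\F_2$, $q\mapsto q(x)$. Thus $\overline{x+y}=\bar x+\bar y+x\cdot y$. Let $B_j$ be the space of functions on $\Omega$ that are polynomials of degree at most $j$ in the $\bar x$, and put $B_{-1}=0$. The square-free monomials of degree at most $j$ in the $\bar a_i,\bar b_i$ form a basis, and
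$$B_j/B_{j-1}=\wedge^j(H/2).$$

We use the following results of Johnson \cite{Jo1,Jo3,Jo4}; see \cite{BMP} for a recent account. The maps $\tau$ and $\sigma$ are $\Mod_{g,1}$-equivariant and compatible with inclusions of subsurfaces. If $q$ is the self-linking form of a Heegaard embedding, then $\sigma(f)(q)$ is the Rochlin invariant of the homology sphere obtained by regluing along $f$. For a separating twist and for a bounding pair map,
\begin{equation}\label{eq:sigma}
\sigma(T_\delta)=\sum_i\bar u_i\bar v_i,\qquad
\sigma(T_cT_{c'}^{-1})=(\bar c+1)\sum_i\bar u_i\bar v_i .
\end{equation}
Here $u_i,v_i$ is a symplectic basis for the handles cut off from the boundary by $\delta$, respectively by $c\cup c'$. Also $\tau(T_\delta)=0$. Finally, for $g\ge3$ the pair $(\tau,\sigma)$ gives an isomorphism
\begin{equation}\label{eq:H1}
H_1(\I_{g,1},\Z)\cong\{(t,f)\in\wedge^3H\times B_3:\ t\text{ and }f\text{ agree in }\wedge^3(H/2)\}.
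\end{equation}
The torsion subgroup is $B_2=\sigma(\K_{g,1})$. So $H^1(\I_{g,1})=B_3^*$, and a class is integral exactly when it vanishes on $B_2$.

\subsection{Squares and fourth powers}

\begin{lemma}\label{lem:fourth}
Let $g\geq3$ and $\theta\in H^1(\I_{g,1})$. Then $\theta^4=0$. If $\theta$ is integral, then $\theta^2=0$.
\end{lemma}

\begin{proof}
The second statement holds because $\theta^2=\Sq^1\theta$ is a Bockstein.

Fix a Heegaard embedding with self-linking form $q$. Let $\lambda(f)$ be the Casson invariant of the homology sphere determined by $f$. It reduces mod $2$ to $\theta_q(f):=\sigma(f)(q)$. Morita \cite{Mo} (see also \cite{Pi}) proved that
\begin{equation}\label{eq:morita}
\lambda(ff')-\lambda(f)-\lambda(f')=2J(\tau(f),\tau(f'))
\end{equation}
for an integer-valued bilinear form $J$ on $\wedge^3H$. Hence the Bockstein $\theta_q^2$ is represented by the cocycle $J(\tau,\tau)$. This is a sum of products of integral classes, so its square is zero.

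The group $\Mod_{g,1}$ is transitive on forms of Arf invariant zero, so $\theta_q^4=0$ for all such $q$. A form of Arf invariant one extends to a form of Arf invariant zero in genus $g+1$. By restriction, $\theta_q^4=0$ for every $q\in\Omega$. The $\theta_q$ span $B_3^*$, and the fourth power map is additive.
\end{proof}

\section{Small sets of classes}

To prove Theorem~\ref{thm:free} we differentiate a supposed relation, by pairing it with a cycle supported on a genus three subsurface. The subsurface must be chosen so that the given classes stay independent on its complement.

\subsection{Choosing a subsurface}

Let $0\ne\theta\in B_3^*$, and let $j$ be least such that $\theta$ is nonzero on $B_j$. Then $\theta$ induces a nonzero alternating $j$-form on $H/2$, which we call its \emph{symbol}. The class is integral exactly when $j=3$. If the symbol is nonzero on the homology of a subsurface $S$ of genus at least three, then the restriction of $\theta$ to $\I(S)$ is nonzero and has the same $j$.

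\begin{lemma}\label{lem:choose}
Let $\Theta\subset B_3^*$ have dimension $m$, let $0\neq\theta_0\in\Theta$, and suppose $2g\ge m+13$. There are disjoint subsurfaces $S'$ and $S''$, of genus $3$ and $g-3$, such that the symbol of $\theta_0$ is nonzero on $S'$ and the symbol of every nonzero $\theta\in\Theta$ is nonzero on $S''$.
\end{lemma}

\begin{proof}
We choose independent vectors $z_1,\dots,z_6\in H/2$ one at a time, keeping all symbols nonzero on $W_i=\langle z_1,\dots,z_i\rangle^\perp$.

A nonzero alternating $j$-form $\phi$ on $W_{i-1}$ vanishes on a hyperplane $\ker\ell$ exactly when $\ell\wedge\phi=0$. The solutions $\ell$ of this equation, including $0$, form a space of dimension at most $j\le3$. The map $H/2\to W_{i-1}^*$ given by the intersection form has kernel $\langle z_1,\dots,z_{i-1}\rangle$. So fewer than $2^m\cdot2^3\cdot2^5=2^{m+8}$ vectors are forbidden as $z_i$.

We impose further conditions. Let $\phi_0$ be the symbol of $\theta_0$ and $j_0$ its degree. For $i\le j_0$ we require $\phi_0(z_1,\dots,z_i,-)\neq0$, which excludes only a proper subspace. For $i=4,5,6$ we require $z_i\cdot z_{i-3}=1$, and $z_i\cdot z_l=0$ for all other $l<i$. At each step at least $2^{2g-5}\ge2^{m+8}$ vectors meet these conditions, so a choice is possible.

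The Gram matrix of $z_1,\dots,z_6$ has block form $\left(\begin{smallmatrix}*&I\\ I&0\end{smallmatrix}\right)$, so their span $V$ is nondegenerate. Since $\Mod_{g,1}$ maps onto $\Sp(2g,\F_2)$, the splitting $V\oplus V^\perp$ is realized by disjoint subsurfaces $S',S''$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}

Let $C$ be the truncated polynomial algebra in the statement. By Lemma~\ref{lem:fourth} it maps to $H^*(\I_{g,1})$. The partial derivatives $\partial/\partial\theta_i$ are well defined on $C$. The \emph{weight} of a monomial is the total number of ones in the binary expansions of its exponents; it is at most $2m$. We prove the following by induction on $n$.

\begin{quote}
If $0\neq P\in C$ is homogeneous, its monomials have weight at most $n$, and $2g\ge m+7+6n$, then $P\ne0$ in $H^*(\I_{g,1})$.
\end{quote}

The case $n=2m$ gives the theorem. Constants are nonzero, so assume that $P$ has positive degree. Then $n\ge1$ and Lemma~\ref{lem:choose} applies. For any $S',S''$ it provides, $\Theta$ restricts injectively to $\I(S'')$ and keeps the same integral subspace. So the statement for $n-1$ holds on $S''$. On $\I(S')\times\I(S'')$ each $\theta$ pulls back to $\theta\otimes1+1\otimes\theta$. It suffices to find a homology class of $\I(S')$ whose slant product with $P$ is given by a nonzero element of $C$ of weight at most $n-1$.

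Suppose first that some exponent in $P$ is odd. Then the linear map
$$\Theta^*\to C,\qquad y\mapsto\partial_yP=\sum_i\theta_i(y)\,\partial P/\partial\theta_i$$
is nonzero. Choose $\theta_0\ne0$ vanishing on its kernel, and apply Lemma~\ref{lem:choose}. There is $y\in H_1(\I(S'),\F_2)$ with $\theta_0(y)=1$. The slant product of $P$ with $y$ is $\partial_yP\ne0$, as required.

Otherwise $P=Q(\theta_{r+1}^2,\dots,\theta_m^2)$, with $Q$ square-free and nonconstant. Choose $0\ne\theta_0\in\langle\theta_{r+1},\dots,\theta_m\rangle$ vanishing on the kernel of $y\mapsto\partial_yQ$, and apply Lemma~\ref{lem:choose}. Since $\theta_0$ is not integral, there is $y\in H_1(\I(S'),\Z)$ of order two with $\theta_0(y)=1$. Write $y$ as the Bockstein of $z\in H_2(\I(S'),\F_2)$. Then $\langle\theta^2,z\rangle=\theta(y)$ for all $\theta$. The slant product of $P$ with $z$ is therefore $(\partial_yQ)(\theta_{r+1}^2,\dots,\theta_m^2)\neq0$. \qed

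\medskip
Corollary~\ref{cor:infinite} follows. Indeed, $H^*(\I_\infty)$ is the inverse limit of the $H^*(\I_{g,1})$, so the stated relations hold. A finite dimensional subspace of $H^1(\I_\infty)$ restricts injectively, with the same integral subspace, once $g$ is large. So there are no other relations.

\section{Mess subgroups and the top degree}

Take nested subsurfaces $\Sigma_{1,1}\subset\dots\subset\Sigma_{g,1}$, with $\Sigma_{h,1}$ carrying the first $h$ handles. Write $B_j(h)$ for the corresponding spaces of Boolean polynomials, and put $\Arf_h=\sum_{i\le h}\bar a_i\bar b_i$. For $h\ge2$, capping the boundary gives the Birman exact sequence
$$1\to P_h\to\I_{h,1}\to\I_h\to1,$$
where $P_h$ is the fundamental group of the unit tangent bundle of $\Sigma_h$.

\subsection{The disk-pushing subgroup}

The image $\sigma(P_h)$ was found by Johnson. We need it in the following form.

\begin{lemma}\label{lem:push}
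For $h\ge2$, the map $\sigma$ induces an injection
$$H_1(P_h,\F_2)\to B_3(h)/B_3(h-1).$$
If $P_h\le G\le\I_{h,1}$, then $H^*(G)$ is generated by $H^*(G/P_h)$ and the classes pulled back from $B_3(h)^*$.
\end{lemma}

\begin{proof}
The group $P_h$ is generated by the boundary twist and by bounding pair maps of genus $h-1$, obtained by pushing the disk along nonseparating loops $c$. By \eqref{eq:sigma} and $\bar c(\bar c+1)=0$, these map to $\Arf_h$ and $(\bar c+1)\Arf_h$. So $\sigma(P_h)=B_1(h)\Arf_h$. For $\ell\in B_1(h-1)$ and $s,t\in\F_2$,
$$(\ell+s\bar a_h+t\bar b_h)\Arf_h=(\ell+s\bar a_h+t\bar b_h)\Arf_{h-1}+(\ell+s+t)\bar a_h\bar b_h .$$
This lies in $B_3(h-1)$ only if $s=t=0$ and $\ell=0$. Thus the image of $P_h$ in the quotient has dimension $2h+1$, which is the dimension of $H_1(P_h,\F_2)$.

The Euler number $2-2h$ is even. By the Gysin sequence, $H^*(P_h)$ is free over $H^*(\Sigma_h)$ on $1$ and a class of degree one, so it is generated in degree one. All its degree one classes come from $B_3(h)^*$. The Leray-Hirsch theorem gives the last statement.
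\end{proof}

\subsection{Proof of Theorem~\ref{thm:top}}

Following Mess \cite{Me}, let $\Gamma_1=\I_{1,1}\cong\Z$ and $\Gamma_h=P_h\Gamma_{h-1}\le\I_{h,1}$. The group $\I_{h-1,1}$ injects into $\I_h$, so $\Gamma_h=P_h\rtimes\Gamma_{h-1}$. The action on $P_h$ preserves the orientations of the base and the fiber. Hence $\Gamma_h$ is an orientable Poincar\'e duality group of dimension $3h-2$.

By Lemma~\ref{lem:push}, every functional on $B_3(h-1)$ extends to one on $B_3(h)$ that vanishes on $\sigma(P_h)$. By induction and the second part of that lemma, $H^*(\Gamma_h)$ is generated by classes from $B_3(h)^*$. The induction starts because $\Arf_1\neq0$. Thus $A_g$ maps onto $H^*(\Gamma_g)$. A functional vanishing on $\sigma(P_g)$ descends to $\I_g$, so the algebra generated by $H^1(\I_g)$ maps onto $H^*(\Gamma_{g-1})$. Both targets are generated in degree one and nonzero in their top degree. This proves (1).

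For (2), the case $k=1$ is Johnson's. For the other cases it suffices to find a mod $2$ class $v$ of degree $k$ with $\Sq^1v\ne0$. Indeed, $v$ is then nonzero on the integral Bockstein of some class in $H_{k+1}(-,\F_2)$. That Bockstein has order two, and $v$ splits off the subgroup it generates.

Let $h\ge2$, and choose $\theta\in B_3(h)^*$ with $\theta(\Arf_2)=1$. The fiber class has order two in $H_1(P_2,\Z)$, since the Euler number is $-2$. So $\theta^2\ne0$ on $P_2$, and hence on $\Gamma_h$. By duality there is $u\in H^{3h-4}(\Gamma_h)$ with $\theta^2u\ne0$. By orientability $\Sq^1$ into the top degree is zero, so
$$0=\Sq^1(\theta u)=\theta^2u+\theta\Sq^1u .$$
Therefore $\Sq^1u\ne0$.

The group $P_{h+1}$ contains the boundary twist and a bounding pair map supported outside $\Sigma_{h,1}$. They commute with each other and with $\Gamma_h$, and they are independent in $B_3(h+1)/B_3(h)$. So for $i=0,1,2$ we get a subgroup $\Gamma_h\times\Z^i\le\Gamma_{h+1}$ onto whose cohomology $H^*(\Gamma_{h+1})$ maps. The product of $u$ with the top class of $\Z^i$ has nonzero $\Sq^1$.

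It follows that $\Sq^1$ is nonzero on $H^k(\Gamma_n)$ for $2\le k\le3n-4$. Take $n=g$ for $\I_{g,1}$ and $n=g-1$ for $\I_g$, and lift along the surjections above. \qed

\section{Abelian cycles}

Commuting elements $f_1,\dots,f_k$ of a group define a map from $\Z^k$. The image of the fundamental class is the \emph{abelian cycle} $\{f_1,\dots,f_k\}$. In this section we form sums of abelian cycles that act as products of classes in $H_1(\I_{g,1},\Z)$, allowing a factor to be repeated. Related multilinear extensions occur rationally in \cite{MP}.

\subsection{Frames}

Fix $d\in\{2,3\}$. A \emph{block} is a $d$-tuple $x$ of pairwise orthogonal vectors in $H$. Using \eqref{eq:H1}, define $[x]\in H_1(\I_{g,1},\Z)$ by
$$[u,v]=(0,\bar u\bar v),\qquad [u,v,w]=(u\wedge v\wedge w,\ \bar u\bar v\bar w).$$
This is multilinear on any isotropic subgroup of $H$.

A \emph{frame} is a list of blocks $x_1,\dots,x_k$ whose $dk$ vectors are pairwise orthogonal and form part of a basis of $H$. These vectors extend to a symplectic basis. So there are disjoint subsurfaces $S_1,\dots,S_k$ of genus $d$ with $x_i\subset H_1(S_i,\Z)$.

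There are also $f_i\in\I(S_i)$ representing $[x_i]$. For $d=3$ this follows from \eqref{eq:H1}. For a block $(u,v)$, choose $u'\in H_1(S_i,\Z)$ with $u\cdot u'=1$ and $v\cdot u'=0$. Multiply the twists about genus one separating curves in $S_i$ that cut off $\langle u,u'\rangle$ and $\langle u,u'+v\rangle$, and use \eqref{eq:sigma}. Put
$$c(x_1,\dots,x_k)=\{f_1,\dots,f_k\}\in H_k(\I_{g,1},\Z).$$

\begin{proposition}\label{prop:frame}
Suppose $g>dk$. Then $c(x_1,\dots,x_k)$ depends only on the frame. Moreover,
$$c(\dots,v-v',\dots)=c(\dots,v,\dots)-c(\dots,v',\dots)$$
whenever $v$, $v'$ and the other $dk-1$ vectors are pairwise orthogonal and form part of a basis of $H$.
\end{proposition}

\begin{proof}
We use one observation throughout. Let $S$ be a subsurface of genus at least three, disjoint from $S_l$ for all $l\ne i$. Then $f\mapsto\{f_1,\dots,f,\dots,f_k\}$, with $f$ in place $i$, is a homomorphism on $\I(S)$. By \eqref{eq:H1} for $S$, its value depends only on $(\tau(f),\sigma(f))$.

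Let $S_0$ be a subsurface of genus $g-dk$ disjoint from $S_1,\dots,S_k$. Let $S_i^+$ be obtained by joining $S_i$ to $S_0$ with a band that misses the other $S_l$. The observation for $S_i^+$ shows that the cycle does not depend on the choice of $f_i$.

Any two systems of subsurfaces for the same frame differ by a mapping class. We may assume that it fixes every vector of the frame, because $\Sp(2d,\Z)$ is transitive on bases of Lagrangian summands. So we must show that the cycle is invariant under the subgroup $G\le\Sp(2g,\Z)$ fixing these vectors. By the observation, it is invariant under the subgroup $G_i\le\Sp(H_1(S_i^+,\Z))$ fixing the vectors of $x_i$.

We claim that the $G_i$ generate $G$. Put $H_0=H_1(S_0,\Z)$. For orthogonal $u,v$ let
$$E_{u,v}(h)=h+(h\cdot u)v+(h\cdot v)u.$$
The group $G$ is the semidirect product of $\Sp(H_0)$ with a two-step unipotent group. The latter is generated by the transvections along frame vectors $u$, the $E_{u,v}$ with $v\in H_0$, and the $E_{u,u'}$ with $u'$ another frame vector. Each of these lies in some $G_i$, except for $E_{u,u'}$ with $u,u'$ in different blocks. But $[E_{u,v},E_{u',v'}]=E_{u,u'}^{\pm1}$ when $v,v'\in H_0$ and $v\cdot v'=1$. This proves the claim.

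For the last statement, choose a subsurface of genus $d+1$ carrying $v$, $v'$ and the rest of their block, disjoint from subsurfaces for the other blocks. Apply the observation and the multilinearity of $[x]$.
\end{proof}

\subsection{Products and powers}

Let $y_1,\dots,y_k$ be blocks in the span of the first $h$ handles. Suppose that their $n=dk$ vectors $v_1,\dots,v_n$ are pairwise orthogonal; they need not be independent. Let $s_1,\dots,s_n$ be distinct elements of $\{a_{h+1},\dots,a_g\}$. For each $\epsilon\in\{0,1\}^n$, the vectors $s_l+\epsilon_lv_l$ form a frame. Define
\begin{equation}\label{eq:z}
z(y_1,\dots,y_k)=\sum_{\epsilon}(-1)^{n-\sum\epsilon_l}\,c(s_1+\epsilon_1v_1,\dots,s_n+\epsilon_nv_n).
\end{equation}

\begin{proposition}\label{prop:products}
The image of $z(y_1,\dots,y_k)$ in the homology of the abelian group $H_1(\I_{g,1},\Z)$ is $[y_1]\wedge\dots\wedge[y_k]$. If $g\ge h+n+1$, then $z(y_1,\dots,y_k)$ does not depend on the choice of the $s_l$.
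\end{proposition}

\begin{proof}
The image of $c(x_1,\dots,x_k)$ is $[x_1]\wedge\dots\wedge[x_k]$. The alternating sum factors over the blocks, and by multilinearity the $i$th factor is $[y_i]$.

If $s'$ is an unused element of $\{a_{h+1},\dots,a_g\}$, then Proposition~\ref{prop:frame} gives, with all other entries fixed,
$$c(s_l+v_l)-c(s'+v_l)=c(s_l-s')=c(s_l)-c(s').$$
So replacing $s_l$ by $s'$ does not change \eqref{eq:z}. With one spare element, such replacements connect any two choices.
\end{proof}

\begin{corollary}\label{cor:primitive}
Let $y$ be a block of $d$ basis vectors from distinct handles. Let $k$ be a power of $2$, with $g\ge d+dk+1$. Then the class $z_k(y)=z(y,\dots,y)\in H_k(\I_{g,1},\F_2)$ pairs to zero with every product of two classes of positive degree.
\end{corollary}

\begin{proof}
Renumber the handles so that $y$ lies in the first $d$. The mod $2$ coproduct of an abelian cycle is the sum, over subsets of its entries, of the cycle on the subset tensored with the cycle on the complement. Apply this to \eqref{eq:z} and use independence of the $s_l$. With $z_0=1$, the coproduct of $z_k(y)$ is
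$$\sum_i\binom ki z_i(y)\otimes z_{k-i}(y).$$
The coefficients with $0<i<k$ are even.
\end{proof}

\section{The $K$-theory of Torelli bundles}

\subsection{The universal bundle}

Let $Y$ be a finite connected complex with a map to the classifying space of $\I_{g,1}$. Every homology class is carried by such a complex. So, with field coefficients, we may define cohomology classes and check relations naturally in $Y$.

Over $Y$ there is a smooth $\Sigma_g$-bundle $\pi:E\to Y$ containing a trivial disk bundle $D\times Y$. The monodromy is trivial on homology. By the Serre spectral sequence of the pair, each $\alpha\in H^1(\Sigma_g,\Z)$ extends uniquely to $H^1(E,D\times Y;\Z)$. We use the same letter for the extension. By Johnson's mapping torus description of $\tau$ \cite{Jo3} (see also \cite{Sal}),
\begin{equation}\label{eq:tau}
\pi_!(\alpha\beta\gamma)=\pm\langle\alpha\wedge\beta\wedge\gamma,\tau\rangle\in H^1(Y,\Z),
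\end{equation}
with a universal sign. In particular this class is pulled back from the torus $T=K(\wedge^3H,1)$.

Collapsing the complement of the interior of $D\times Y$ gives a map $E\to S^2$. Let $u$ be the pullback of the fundamental class, so that $\pi_!u=1$ and $u\alpha=0$. Let $e_1,\dots,e_{2g}$ be the basis of $H^1(\Sigma_g,\Z)$ dual to the $a_i,b_i$. Define $e_i^\#$ by $e_i\cdot e_j^\#=\delta_{ij}$.

By Leray-Hirsch, $H^*(E,\Z)$ is free over $H^*(Y,\Z)$ on $1,e_1,\dots,e_{2g},u$. A product $\alpha\beta$ vanishes on the section given by a point of $\partial D$, as do $u$ and the $e_i$. Hence
\begin{equation}\label{eq:product}
\alpha\beta=(\alpha\cdot\beta)u+\sum_i m_i(\alpha,\beta)\,e_i,
\qquad m_i(\alpha,\beta)=\pi_!(\alpha\beta e_i^\#).
\end{equation}
The formula for $m_i$ is found by multiplying by $e_i^\#$ and applying $\pi_!$. By \eqref{eq:tau} we regard $m_i(\alpha,\beta)$ as an element of $H^1(T,\Z)$.

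\subsection{Relations from complex $K$-theory}

We use $\Z/2$-graded complex $K$-theory. An integer class $x$ of degree one is a map to $S^1$, and we write $\hat x\in K^1$ for the pullback of the generator. Thus $K^*(T)$ is the exterior algebra on $H^1(T,\Z)$. For two such classes, $1+\hat x\hat y$ is the line bundle with first Chern class $xy$, as one checks on $S^1\times S^1$.

Let $1+\hat u$ be the line bundle with first Chern class $u$. Then $\hat u^2=0$, because $\hat u$ comes from $S^2$. Also $\hat u\hat e_i=0$, because the two factors have disjoint supports. The ring $K^*(E)$ is free over $K^*(Y)$ on $1,\hat e_1,\dots,\hat e_{2g},\hat u$.

A line bundle is determined by its first Chern class. So \eqref{eq:product} gives an isomorphism of line bundles, which reads
\begin{equation}\label{eq:Kproduct}
\hat\alpha\hat\beta=(\alpha\cdot\beta)\hat u+\Pi(\alpha,\beta),
\qquad
\Pi(\alpha,\beta)=\prod_i\bigl(1+\hat m_i(\alpha,\beta)\,\hat e_i\bigr)-1 .
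\end{equation}

Let $M$ be the free $K^*(T)$-module on the exterior monomials of positive degree in the symbols $\hat e_i$. It is closed under multiplication, it contains the $\Pi(\alpha,\beta)$, and it maps to $K^*(E)$. Define a $K^*(T)$-linear map $\varphi:M\to K^*(T)$ on monomials with increasing indices by
\begin{align*}
\varphi(\hat e_i)&=0,\\
\varphi(\hat e_i\hat e_j)&=e_i\cdot e_j+\varphi(\Pi(e_i,e_j)),\\
\varphi(\hat e_i\hat e_j\nu)&=\varphi(\Pi(e_i,e_j)\nu)\qquad(\deg\nu>0).
\end{align*}
The coefficients of $\Pi$ lie in the nilpotent augmentation ideal of $K^*(T)$. So this recursion has a unique solution, and the same is true after pulling back to $Y$. By \eqref{eq:Kproduct}, the coefficient of $\hat u$ in $K^*(E)$ satisfies the same recursion. That coefficient is therefore the pullback of $\varphi$.

\begin{proposition}\label{prop:R}
Suppose $\alpha\cdot\beta=\alpha\cdot\gamma=0$, and put
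$$R=\varphi\bigl(\Pi(\alpha,\beta)\,\Pi(\alpha,\gamma)\bigr)\in K^0(T).$$
Then $\tau^*c_k(R)=0$ in $H^{2k}(\I_{g,1},\F_p)$ for every $k\ge1$ and every prime $p$.
\end{proposition}

\begin{proof}
By \eqref{eq:Kproduct}, the product $\Pi(\alpha,\beta)\Pi(\alpha,\gamma)$ maps to $\hat\alpha\hat\beta\hat\alpha\hat\gamma$. This is zero, since $\hat\alpha$ is pulled back from a circle. So $R$ pulls back to zero on every $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
Let $\alpha,\beta,\gamma$ be the basis classes dual to $a_1,a_2,a_3$. We show that $c_k(R)$, written in any way as a polynomial in degree one classes, is a minimal relation.

For each of the $2k-1$ indices $4\le i\le 2k+2$, put
$$x_i=[a_1,a_2,a_i],\qquad y_i=[a_1,a_3,b_i].$$
These elements freely generate a subgroup of $H_1(\I_{g,1},\Z)$. Let $T_0$ be its classifying torus. It maps to $T$, and $H_*(T_0,\F_p)$ is the exterior algebra on the $x_i,y_i$. Write $x_i^*,y_i^*$ for the dual classes and $\omega_i=x_i\wedge y_i$. Let
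$$\zeta=\sum_{i_1<\dots<i_k}\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\in H_{2k}(T_0,\F_p).$$

\medskip\noindent
\emph{Step 1: $c_k(R)$ is nonzero on $\zeta$.}
On $T_0$, the sum in \eqref{eq:product} is $\pm\sum x_i^*b_i^*$ for $(\alpha,\beta)$ and $\pm\sum y_i^*a_i^*$ for $(\alpha,\gamma)$. Here $a_i^*,b_i^*$ are the basis classes dual to $a_i,b_i$. If $e,e'$ are basis classes from handles of index at least $4$, then all $m_l(e,e')$ vanish on $T_0$. So on $T_0$ the map $\varphi$ sends $\hat e\hat e'$ to $e\cdot e'$, and it kills all longer monomials in such classes. Therefore
$$R|_{T_0}=\pm\sum_i\hat x_i^*\hat y_i^*,\qquad c(R)|_{T_0}=\prod_i(1\pm x_i^*y_i^*),$$
with a sign independent of $i$. Thus $\langle c_k(R),\zeta\rangle=\pm\binom{2k-1}{k}$. This is prime to $p$ by Lucas's theorem.

\medskip\noindent
\emph{Step 2: every cap product of $\zeta$ with a class of positive degree comes from $H_*(\I_{g,1},\F_p)$.}
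Here both are viewed in the homology of the abelianization. It suffices to cap with a monomial. If the monomial involves $s\ge1$ indices, the result is zero or $\pm\nu\wedge\zeta'$. The factor $\nu$ is a product of $x$'s and $y$'s with distinct indices among these $s$. The factor $\zeta'$ is the elementary symmetric polynomial of degree $q=k-s$ in the remaining $N=k-1+q$ variables $\omega_i$.

We use the two-row case of the kernel intersection theorem for Specht modules \cite[Corollary 17.18]{Ja}. It says the following, over any field and for $2q\le N$. A square-free form of degree $q$ in $N$ variables is a linear combination of products
$$(\omega_{i_1}-\omega_{j_1})\cdots(\omega_{i_q}-\omega_{j_q})$$
with all indices distinct if and only if, for each set of fewer than $q$ variables, the coefficients of the monomials containing that set sum to zero.

For $\zeta'$ and a set of $q-t$ variables, this sum is $\binom{k-1+t}{t}$. It is divisible by $p$, since $0<t<k$. So $\zeta'$ is such a linear combination. Now
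$$\omega_i-\omega_j=(x_i+x_j)\wedge(y_i-y_j)+x_i\wedge y_j-x_j\wedge y_i,$$
and $(a_i+a_j)\cdot(b_i-b_j)=0$. Hence $\nu\wedge\zeta'$ is a linear combination of products of at most $2k-1$ classes of blocks. In each product, all vectors are pairwise orthogonal and lie in the first $2k+2$ handles. Since $g\ge(2k+2)+3(2k-1)$, Proposition~\ref{prop:products} realizes each product.

\medskip
If $P$ is a relation of degree less than $2k$ and $Q$ has complementary degree, then $\langle PQ,\zeta\rangle=\pm\langle P,\zeta\cap Q\rangle=0$ by Step 2. By Step 1, $c_k(R)$ is not a sum of such products.
\end{proof}

\subsection{Generators from the Dirac operator}

Fix a spin structure on $\Sigma_g$, viewed as a double cover of the oriented frame bundle. The Torelli group preserves it up to isomorphism \cite{Jo2}. So a Torelli diffeomorphism fixing $D$ has a unique lift that is the identity over $D$. These lifts make the vertical tangent bundle of $E$ spin. The Atiyah-Bott-Shapiro orientation \cite{ABS} then gives a map
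$$\pi_!:KO^n(E)\to KO^{n-2}(Y),$$
the topological index of the fiberwise Dirac operator.

For $\alpha\in H^1(\Sigma_g,\Z)$, let $\tilde\alpha\in KO^1(E)$ be the pullback of the generator of $KO^1(S^1)=\Z$ under the map $\alpha:E\to S^1$. Let $\eta\in KO^{-1}(\mathrm{pt})$ be the nonzero element. Define virtual real vector bundles over $Y$ by
$$X(\alpha,\beta)=\pi_!(\tilde\alpha\tilde\beta),\qquad
X(\alpha,\beta,\gamma)=\eta\cdot\pi_!(\tilde\alpha\tilde\beta\tilde\gamma).$$
Their Stiefel-Whitney classes are natural in $Y$, so they define classes in $H^*(\I_{g,1})$.

\begin{lemma}\label{lem:w1}
The class $w_1X(\alpha,\beta,\gamma)$ is the functional $\alpha\wedge\beta\wedge\gamma$ on $B_3/B_2$. The restriction of $w_1X(\alpha,\beta)$ to $B_2$ is the functional $\alpha\wedge\beta$ on $B_2/B_1$.
\end{lemma}

\begin{proof}
Take $Y=S^1$. The class $\tilde\alpha\tilde\beta\tilde\gamma$ is pulled back from the generator of $\widetilde{KO}{}^3(S^3)$ by a map of degree $\langle\alpha\beta\gamma,[E]\rangle$. Its image under $\pi_!$ is that multiple of a generator of $KO^1(S^1)$. Multiplication by $\eta$ sends the generator to $L-1$, where $L$ is the M\"obius bundle. The first statement now follows from \eqref{eq:tau}.

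For the second, it suffices to evaluate on a twist $T_\delta$, where $\delta$ bounds a subsurface $S$ not containing $D$. We claim that the chosen lift of $T_\delta$ is the deck transformation over $S$. A framing of $S$, restricted to the null-homologous curve $\delta$, lifts to a closed loop in the double cover. The tangent framing of $\delta$ differs from it by $\chi(S)$ turns, an odd number. So the tangent framing of $\delta$ does not lift to a closed loop. As we cross the annulus supporting $T_\delta$, the image of the tangent frame travels once around this loop. The lift therefore changes sign across the annulus, which proves the claim.

Represent $\alpha$ and $\beta$ by maps that send the annulus and $D$ to the base point. Then $\tilde\alpha\tilde\beta$ is a sum of two classes, one supported on each side of the annulus. On each side the bundle and the maps are products. The spin structure is the product one on the side of $D$, and is twisted by $L$ on $S$. Such a twist multiplies the Thom class by $L$. So $X(\alpha,\beta)$ is $nL$ plus a trivial bundle, where $n=\int_S\alpha\beta$. Comparison with \eqref{eq:sigma} finishes the proof.
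\end{proof}

\begin{lemma}\label{lem:wk}
Let $X$ be one of the bundles above, and let $f_i\in\I(S_i)$ for disjoint subsurfaces $S_1,\dots,S_k$. Then
$$\langle w_kX,\{f_1,\dots,f_k\}\rangle=\prod_i\langle w_1X,f_i\rangle.$$
\end{lemma}

\begin{proof}
Take $Y=(S^1)^k$, and cut $E$ along the $\partial S_i\times Y$. This gives pieces $E_i$ with fiber $S_i$, and a product piece $E_0$ with connected fiber containing $D$. The chosen lift of $f_i$ is the identity outside $S_i$. So $E_i$, with its spin structure, is pulled back from the $i$th circle, and $E_0$ has the product spin structure.

Represent each of $\alpha,\beta,\gamma$ on $\Sigma_g$ by a map sending $D$ and neighborhoods of the $\partial S_i$ to the base point. Since $f_i\in\I(S_i)$, the map on $S_i$ extends over the mapping torus of $f_i$, relative to the boundary. These extensions glue to a map on $E$. By uniqueness, it represents the canonical extension of the class.

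By excision, the product of the resulting $KO$-classes is a sum of classes supported in the pieces. Hence $X=X_0+X_1+\dots+X_k$, where $X_0$ is trivial and $X_i$ is pulled back from the $i$th circle. So $w(X)=\prod_i(1+w_1X_i)$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generators}]
Let $y$ and $y'$ range over the sets of two or three basis vectors from distinct handles. There are $4\binom g2+8\binom g3$ of these. Let $X(y')$ be the bundle defined by the basis classes dual to $y'$.

Apply Lemma~\ref{lem:wk} to each term of \eqref{eq:z}. The sum factors over the blocks and gives
\begin{equation}\label{eq:pairing}
\langle w_kX(y'),z_k(y)\rangle=\langle w_1X(y'),[y]\rangle^k .
\end{equation}
By Lemma~\ref{lem:w1}, this is $1$ when $y=y'$. It is $0$ when $y\neq y'$ and $|y|\le|y'|$. So the matrix \eqref{eq:pairing} is invertible. By Corollary~\ref{cor:primitive}, the $z_k(y)$ annihilate all products of classes of positive degree. The $w_kX(y')$ are therefore linearly independent modulo such products. This proves the theorem for $\I_{g,1}$.

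By Lemma~\ref{lem:push}, the ring $H^*(\I_{g,1})$ is generated by $H^*(\I_g)$ and classes of degree one. Since $k\ge2$, the bound passes to $\I_g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
Take $d=k=2$ and $y=(a_1,a_2)$, so that $g\ge7$ suffices in Corollary~\ref{cor:primitive}. By construction and bilinearity, the integer class $z(y,y)$ is a signed sum of abelian cycles $\{T_\delta,T_{\delta'}\}$, with $\delta,\delta'$ disjoint separating curves. By Proposition~\ref{prop:products}, its image in the homology of the abelianization is $[y]\wedge[y]=0$. So its image in $H_2(\I_g,\Z)$ is killed by the BCJ homomorphism of $\I_g$.

On the other hand, $w_2X(y)$ is nonzero on $z(y,y)$, by \eqref{eq:pairing}. By Lemma~\ref{lem:push}, $w_2X(y)$ is a class pulled back from $H^2(\I_g)$ plus a sum of products of degree one classes. The products vanish on $z(y,y)$. Hence the image of $z(y,y)$ in $H_2(\I_g,\Z)$ is nonzero.
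\end{proof}

\end{document}
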